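\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]

\renewcommand{\u}{{\bf u}}
\renewcommand{\H}{{\bf H}}
\newcommand{\J}{{\bf J}}
\newcommand{\w}{{\bf w}}
\newcommand{\I}{{\bf I}}
\newcommand{\T}{{\mathbb T}^3}
\newcommand{\Dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\na}{\nabla}
\newcommand{\f}{\frac}
\newcommand{\ve}{\varepsilon}
\newcommand{\Th}{\Theta}
\newcommand{\B}{{\mathcal B}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\R}{{\mathcal R}}
\newcommand{\W}{{\mathcal W}}
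\newcommand{\Z}{{\mathcal Z}}

\title[Global Smooth Magnetohydrodynamic Flows]
{Global smooth solutions to the three-dimensional full compressible
magnetohydrodynamic equations with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The equations of viscous, compressible, heat-conducting magnetohydrodynamics
are studied on the three-dimensional torus, with Newtonian stress and
Fourier's law. Both viscosity coefficients grow with the temperature. At high
density the bulk viscosity becomes large and the heat capacity becomes
proportionally small. For a class of such constitutive laws, fixed
independently of the data, every smooth initial state with positive density
and temperature is shown to generate a unique global smooth solution. No
smallness or symmetry is assumed. The result is new also without the magnetic
field.
\end{abstract}

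\maketitle

\section{Introduction}

Magnetohydrodynamics (MHD) describes a conducting fluid together with the
magnetic field that it carries. In a compressible flow, friction and electric
resistance turn mechanical and magnetic energy into heat, and the heat in turn
changes the pressure and the transport coefficients. The density $\rho$, the
velocity $\u$, the temperature $\theta$ and the magnetic field $\H$ obey
\begin{subequations}\label{mhd}
\begin{align}
&\rho_t+\Dv(\rho\u)=0,\\
&(\rho\u)_t+\Dv(\rho\u\otimes\u)+\na p=(\na\times\H)\times\H+\Dv\Psi,\\
&\E_t+\Dv\big(\u(\E'+p)\big)
=\Dv\big((\u\times\H)\times\H+\nu\H\times(\na\times\H)+\u\Psi+\kappa\na\theta\big),\\
&\H_t-\na\times(\u\times\H)=-\na\times(\nu\na\times\H),\qquad \Dv\H=0.
\end{align}
\end{subequations}
Here $\Psi=\mu(\na\u+\na\u^T)+\lambda\Dv\u\,\I$ is the viscous stress,
$\E'=\rho(e+\f12|\u|^2)$, and $\E=\E'+\f12|\H|^2$ is the total energy. The
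pressure $p$ and the internal energy $e$ are functions of $(\rho,\theta)$,
$\kappa$ is the heat conductivity, and $\nu>0$ is a constant magnetic
diffusivity.

For large data in three dimensions, the existence theory of \eqref{mhd} has
been a theory of weak solutions. Following Lions \cite{Lions} and Feireisl
\cite{Feireisl}, such solutions were constructed by Ducomet and Feireisl
\cite{DF} and by Hu and Wang \cite{HW}; see \cite{HPZ,LZ} for recent progress
on the barotropic problem. They satisfy the thermal balance only as an
inequality, and their uniqueness and regularity are unknown. Hu and Wang
pointed to the global existence of classical solutions with large data as a
basic problem, even in one dimension. For planar flows see \cite{HSS} and its
references. In two dimensions, Va\u{\i}gant and Kazhikhov \cite{VK} obtained
global smooth barotropic flows when the bulk viscosity is a power of the
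density. Their theory was extended in \cite{HL}, to heat-conducting gases in
\cite{LS}, and to MHD in the works discussed in \cite{LLS}. In three
dimensions, the published results on global strong solutions require a small
quantity \cite{LiuZhong}, a symmetry \cite{Lei}, or a coefficient that is
large in terms of the data together with a condition on the limiting
incompressible flow \cite{DM}. With constant viscosities, smooth barotropic
solutions can blow up \cite{MRRS}.

In this paper we prove global regularity for \eqref{mhd} on
$\T=\mathbb R^3/\mathbb Z^3$, for all smooth initial data
\begin{equation}\label{data}
(\rho,\u,\theta,\H)|_{t=0}=(\rho_0,\u_0,\theta_0,\H_0),
\end{equation}
for a class of constitutive laws that do not depend on the data. To our
knowledge this is the first such result for a compressible Newtonian fluid in
three dimensions. Given $\kappa=\kappa(\theta)$, put
$$K(\theta)=\int_0^\theta\kappa(z)\,dz,\qquad \Th=1+K(\theta),\qquad
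\Phi(\theta)=\theta\int_1^\theta\f{K(z)}{z^2}\,dz.$$
The equations of state are
\begin{equation}\label{eos}
p=p_e(\rho)+\theta p_1(\rho)+\chi(\rho)\Phi(\theta),\qquad
e=P_e(\rho)+\f{\sigma(\rho)}{\rho}K(\theta),
\end{equation}
where $P_e(\rho)=\int_{1/2}^\rho p_e(z)z^{-2}dz$ and $\chi=\sigma-\rho\sigma'$.
Since $\theta\Phi'=\Phi+K$, they satisfy Maxwell's relation
$\rho^2e_\rho=p-\theta p_\theta$. The viscosities are
\begin{equation}\label{visc}
\mu=\Th^\alpha,\qquad \lambda=\f{\Lambda\,\Th^\beta}{\phi(\rho)},
\end{equation}
with $\alpha$ and $\beta$ slightly below $\f12$. The function $\phi$ tends to
zero at high density, and $\sigma$ is comparable to $\phi$. For smooth
solutions the energy equation is equivalent to
\begin{equation}\label{heat}
\sigma(\Th_t+\u\cdot\na\Th)+q\Dv\u=\Delta\Th+\Psi:\na\u+\nu|\na\times\H|^2,
\end{equation}
where $q=\theta p_\theta=\theta p_1+\chi(\Phi+K)$.

The mechanism behind the result is that a large strain heats the fluid and so
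raises its viscosity. A related consideration motivated Ladyzhenskaya's
modified Navier--Stokes equations \cite{Lady}, in which the viscosity depends
directly on the strain. Here the feedback passes through \eqref{heat}, and
there are three difficulties.

First, the differentiated equations contain terms of critical size that couple
$\u$ and $\Th$. For exponents below $\f12$ these terms can be arranged into
nonnegative quadratic forms. For space derivatives, a cancellation of this
kind was found by Lederer and Lewandowski \cite{LL} in a stationary turbulence
model with concave viscosity. We use it both for space derivatives and for
material derivatives, the latter in the framework of Hoff \cite{Hoff}.

Second, the density can be controlled only after $\Dv\u$ is. All estimates
must therefore be independent of the oscillation and of the size of
$1/\phi(\rho)$. In two dimensions with constant $\mu$ this follows from the
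effective viscous flux. Here we test \eqref{heat} with the square of that
flux, which bounds $\Dv\u$ in $L^4$ independently of $\inf\phi$.

Third, where $\lambda$ is very large the isotropic stress behaves like the
pressure of an incompressible fluid, and its time derivative is not controlled
by the dissipation. We remove that derivative with a corrected test function.
The resulting error is only borderline near vacuum, and we gain on it by using
that $\rho$ and $\phi(\rho)$ are never both small.

The paper is organized as follows. Section 2 states the hypotheses and the
main result. Section 3 contains the estimates at a fixed time, and Section 4
the estimates on the material derivatives. In Section 5 we bound the density
and complete the proof.

\section{Constitutive Hypotheses and Main Result}

We treat two laws for $\phi$, defined on an interval $I$ of admissible
densities:
\begin{itemize}
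\item[(A)] $I=(0,1)$ and $\phi(\rho)=1-\rho$;
\item[(B)] $I=(0,\infty)$ and $\phi(\rho)=(1+\rho)^{-b}$, with $b>0$.
\end{itemize}
In both cases $0<\phi\le1$, $\phi$ is convex, $\rho|\phi'|$ is bounded, and
$\rho+\phi$ is bounded away from zero. We assume that
\begin{equation}\label{h1}
\kappa\in C^\infty[0,\infty)\ \text{ is positive and nondecreasing},
\end{equation}
and that $p_e,p_1,\sigma\in C^\infty(I)$ satisfy, for some $\gamma\ge0$ and $C>0$,
\begin{equation}\label{h2}
\begin{cases}
p_e\ge0,\qquad p_e+|p_1|+\rho|p_e'|+\rho|p_1'|\le C(1+\rho)^\gamma,\\
C^{-1}\phi\le\sigma\le C\phi,\qquad \rho|\sigma'|+\rho^2|\sigma''|\le C.
\end{cases}
\end{equation}

\begin{Theorem}\label{mt}
There are absolute constants $\delta_0\in(0,\f1{10}]$, $\Lambda_0\ge1$ and
$N_0\ge1$ with the following property. Let the constitutive laws be
\eqref{eos}--\eqref{visc}, with \eqref{h1}--\eqref{h2} and
\begin{equation}\label{h3}
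\f12-\delta_0\le\alpha<\f12,\qquad \f{1+\alpha}3\le\beta<\f12,\qquad
\Lambda\ge\Lambda_0 .
\end{equation}
Let $\phi$ be given by {\rm(A)}, or by {\rm(B)} with $b\ge N_0(1+\gamma)$.
Then for all $(\rho_0,\u_0,\theta_0,\H_0)\in C^\infty(\T)$ with
$$\rho_0(x)\in I,\qquad\theta_0(x)>0,\qquad\Dv\H_0=0,$$
the problem \eqref{mhd}--\eqref{data} has a unique solution
$$(\rho,\u,\theta,\H)\in C^\infty(\T\times[0,\infty)),\qquad
\rho\in I,\quad\theta>0 .$$
\end{Theorem}

\begin{Remark}
Taking $\H_0=0$ gives the same statement for the compressible
Navier--Stokes--Fourier system.
\end{Remark}

\begin{Remark}
In case (A), $\phi$ is the free volume fraction. A bulk viscosity proportional
to $1/\phi$ is Taylor's law for a liquid with bubbles \cite{Taylor}; see also
\cite{BNP} for singular bulk viscosities. The choice $\sigma=\phi$ stores the
heat in the free volume and gives $\chi=1$. With $\kappa=1+4\theta^3$, for
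example, one may take
$$p=\rho^{5/3}+\rho\theta+\theta\log\theta+\tfrac13\theta^4,\qquad
\rho e=\rho P_e(\rho)+(1-\rho)(\theta+\theta^4).$$
This law is thermodynamically stable: $p_\rho>0$ and $e_\theta>0$.
\end{Remark}

\begin{Remark}
Case (B) is a three-dimensional counterpart of the Va\u{\i}gant--Kazhikhov
model, and no bound on the density is built into it. Take $\kappa=1$,
$p_e=0$, $p_1=R\rho$, and $\sigma=c_v\rho$ on any prescribed compact interval
of densities. On that interval the fluid is the ideal polytropic gas,
$p=R\rho\theta$ and $e=c_v\theta$, and
$$\mu=(1+\theta)^\alpha,\qquad\lambda=\Lambda(1+\theta)^\beta(1+\rho)^b.$$
The theorem does not require $p$ to be monotone in $\rho$.
\end{Remark}

\begin{Remark}
The theorem does not cover constant viscosities, the hard-sphere exponent
$\alpha=\f12$, or a specific heat that is constant at all densities. The decay
of $\sigma$ is essential to our proof of Proposition \ref{ell}. The constants
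$\delta_0$ and $\Lambda_0$ can be computed, but $\delta_0$ is small and we have
not optimized them.
\end{Remark}

\section{A Priori Estimates}

Until Section 5.3 we consider a smooth solution on $[0,T]$, $T\le T_0$, with
$\rho\in I$ and $\theta>0$. We take $\nu=1$; another value changes only the
constants $C$ below.

\subsection{Notation}
Integrals without limits are over $\T$, and $\|\cdot\|_r$ is the norm of
$L^r(\T)$. Write $\dot f=D_tf=f_t+\u\cdot\na f$. Let $L=\na\u$, that is
$L_{ij}=\partial_ju_i$, and let $D$ and $A$ be its symmetric and antisymmetric
parts. Put $d=\Dv\u$, $\J=\na\times\H$, and
$$\psi=\sqrt\Th,\qquad s=\log\Th,\qquad y=\f{\dot\Th}{\Th},\qquad
h=\f{\Lambda d}{\phi}=\f{\lambda d}{\Th^\beta},$$
$$S=2\mu D,\qquad G=\lambda d-p,\qquad\Sigma=S+G\I,\qquad
\M=\H\otimes\H-\tfrac12|\H|^2\I .$$
Note that $|d|\le\phi|h|$. With $\Q=2\mu|D|^2+\lambda d^2+|\J|^2$, the system is
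\begin{subequations}\label{sys}
\begin{align}
\dot\rho&=-\rho d,\label{s1}\\
\rho\dot\u&=\Dv(\Sigma+\M),\label{s2}\\
\sigma\dot\Th&=\Delta\Th+\Q-qd,\label{s3}\\
\dot\H&=\Delta\H+(L-d\I)\H .\label{s4}
\end{align}
\end{subequations}
We use $\f d{dt}\int f=\int(D_t+d)f$, together with $(D_t+d)\rho=0$,
$(D_t+d)\sigma=\chi d$, and
\begin{equation}\label{comm}
\begin{split}
(D_t+d)\Dv\w&=\Dv(\dot\w+d\w-L\w),\\
(D_t+d)\Delta f&=\Dv\big(\na\dot f+(d\I-2D)\na f\big).
\end{split}
\end{equation}
The main quantities are
\begin{align*}
\G&=1+\int\big(\Q+|\na\psi|^2\big),\qquad
Y=1+\int\big(\rho|\dot\u|^2+\phi\Th y^2+|\dot\H|^2\big),\\
\Z&=\int\big(\mu|\dot D|^2+\lambda\dot d^2+\Q y^2+\Th|\na y|^2+|\na\dot\H|^2\big),
\qquad m=\|\Th\|_\infty,
\end{align*}
and
$$Y_*=\sup_{[0,T]}Y+\int_0^T\Z\,dt,\qquad m_*=\sup_{[0,T]}m,\qquad
\bar\rho=1+\sup_{\T\times[0,T]}\rho .$$

The letters $C_0$ and $N$ denote absolute constants. The constants $C,c>0$ may
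depend on the data, on the constitutive laws and on $T_0$, but not on $T$. Set
$$\delta=\tfrac12-\alpha,\qquad\Gamma=m_*^{\delta}\,\bar\rho^{\,1+\gamma}.$$
We write $f\lesssim g$ if $f\le C\Gamma^Ng$, and $f=O(g)$ if $|f|\lesssim g$.
In this sense $\mu$, $\Th^\beta$ and $\phi\lambda$ are all comparable to
$\psi$. If $f\lesssim g+f^ag^{1-a}$ with an absolute $a<1$, then $f\lesssim g$
by Young's inequality. No lower bound on $\rho$ or on $\phi$ is used in
Sections 3 and 4.

\subsection{Energy estimates}

\begin{Lemma}\label{basic}
We have $\theta\ge\exp(-C\bar\rho^{2\gamma})$, and
\begin{gather}
\int\big(\rho|\u|^2+|\H|^2+\phi\Th\big)\le C,\label{en}\\
\|f\|_6\lesssim\|\na f\|_2+\min\Big\{\int\rho|f|,\ \int\phi|f|\Big\}
\quad\text{for } f\in H^1(\T),\label{poin}\\
|p|+|q|\lesssim\Th,\qquad|\dot p|+|\dot q|\lesssim\Th(|d|+|y|).\label{pq}
\end{gather}
\end{Lemma}

\begin{proof}
The total energy is conserved and $\rho P_e\ge-C$, which gives \eqref{en}.
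The mass is conserved, and $\int\phi\ge\phi(\int\rho_0)>0$ by convexity. Hence
\eqref{poin} follows from the Sobolev--Poincar\'e inequality.

Where $\theta\le1$ we have $|\Phi|\le C\theta|\log\theta|$, so that
$q^2\le C\bar\rho^{2\gamma}K$. Since $\lambda d^2-qd\ge-q^2/(4\lambda)$ and
$1/\lambda\le C\sigma$, equation \eqref{s3} gives
$\dot K\ge\sigma^{-1}\Delta K-C\bar\rho^{2\gamma}K$ there. The lower bound on
$\theta$ follows from the minimum principle.

Next, $\dot\theta=\Th y/\kappa$, $\theta p_\theta=q$ and
$\theta q_\theta=q+\chi\theta\kappa$. Where $\theta\le1$, the lower bound gives
$q/\theta=O(1)$, and \eqref{pq} follows. Where $\theta\ge1$, the monotonicity
of $\kappa$ gives $0\le\Phi\le K\log\theta$, $\theta\le CK$ and
$\theta\kappa\ge K\ge c\Th$. Thus $p,q,\rho p_\rho,\rho q_\rho$ are $O(\Th)$,
the logarithm being absorbed in $m_*^\delta$, and \eqref{pq} follows again.
\end{proof}

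\begin{Lemma}\label{first}
We have
\begin{equation}\label{G}
\int\f{\Th^2}\lambda\lesssim\G^{3/4},\qquad\G\lesssim Y^{1/2},\qquad
\int_0^T\G\,dt\lesssim1 .
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{en} and \eqref{poin}, $\|\psi\|_{H^1}^2\lesssim\G$ and
$$\int\f{\Th^2}{\lambda}\lesssim\int\phi\Th^{3/2}
\le\Big(\int\phi\Th\Big)^{3/4}\|\psi\|_6^{3/2}\lesssim\G^{3/4}.$$
Hence $\int\Th|d|\lesssim\G^{7/8}$. Testing \eqref{s3} with $\Th^{-\delta}$
gives
$$\int\Th^{-\delta}\big(\Q+4\delta|\na\psi|^2\big)
=\int\sigma\Th^{-\delta}\dot\Th+O(\G^{7/8}).$$
The integral on the right is at most $CY^{1/2}$ by \eqref{en}. It also equals
$\f1{1-\delta}\f d{dt}\int\sigma\Th^{1-\delta}+O(\G^{7/8})$. These two facts
give the last two estimates.
\end{proof}

In particular, since $\|\na\H\|_2=\|\J\|_2$,
\begin{equation}\label{H4}
\|\H\|_4^4\le C\|\H\|_2\|\H\|_{H^1}^3\lesssim Y^{3/4}.
\end{equation}

\subsection{Elliptic estimates}

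Decompose $\u={\bf v}+\na\Delta^{-1}d$, so that $\Dv{\bf v}=0$. Then $D=E+B$,
where $E$ is the symmetric gradient of ${\bf v}$ and $B=\na^2\Delta^{-1}d$. The
effective viscous flux is
$$F=G+2\mu d=(\lambda+2\mu)d-p .$$

\begin{Proposition}\label{ell}
If $\Lambda\ge\Lambda_0$, then at every time $m\lesssim Y^{3/4}$ and
\begin{equation}\label{ellest}
\|L\|_4^4+\|\psi\|_{H^2}^2+\|\H\|_{H^2}^2+\|\na^2{\bf v}\|_2^2
+\int\Big(\phi h^4+\Th|\na s|^4+\f{|\J|^4}\Th+\f{|\na F|^2}\mu\Big)\lesssim Y .
\end{equation}
\end{Proposition}

\begin{proof}
Put
\begin{align*}
\D&=\int\Big(\mu|\na E|^2+\Th|\na^2s|^2+\Th|\na s|^4
+\f{\mu^2|E|^4+|\J|^4}{\Th}\Big),\\
\W&=\int\lambda^3d^4\Th^{-3\beta}=\f1\Lambda\int\phi h^4 .
\end{align*}

\emph{Step 1: the solenoidal part and the temperature.}
Since $\Dv B=\na d$, equations \eqref{s2} and \eqref{s3} can be written as
\begin{align}
\Dv(2\mu E)+\na F&={\bf f}:=\rho\dot\u-\J\times\H-2(B-d\I)\na\mu,\label{e1}\\
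-\Delta\Th&=2\mu|E|^2+|\J|^2+g,\label{e2}
\end{align}
where $g=4\mu E:B+2\mu|B|^2+\lambda d^2-qd-\sigma\dot\Th$. Testing \eqref{e1}
with $\Delta{\bf v}=2\Dv E$ gives
$$\int\big(2\mu|\na E|^2+\alpha\mu\,\na s\cdot\na|E|^2\big)=\int{\bf f}\cdot\Delta{\bf v}.$$
Let $\zeta=\Delta s+\f12|\na s|^2$. Integration by parts shows that
$\int\zeta\,\Delta\Th=\int\Th|\na^2s|^2$. Testing \eqref{e2} with $-\zeta$
therefore gives
$$\int\big(\Th|\na^2s|^2-2\mu\,\na s\cdot\na|E|^2+(1-2\alpha)\mu|E|^2|\na s|^2\big)
=-\int(|\J|^2+g)\zeta .$$
Multiply this identity by $\alpha/2$ and add it to the previous one. The mixed
terms cancel, and $1-2\alpha\ge0$. Moreover
$$-\int|\J|^2\zeta=\int\Big(\na|\J|^2\cdot\na s-\f12|\J|^2|\na s|^2\Big)
\le2\|\na\J\|_2^2 .$$
Writing $\Th|\na s|^4=\na\Th\cdot\na s\,|\na s|^2$ and integrating by parts
gives $\int\Th|\na s|^4\le C_0\int\Th|\na^2s|^2$. Hence
$\int\Th^{-1}|\Delta\Th|^2\le C_0\int\Th|\na^2s|^2$ as well. The last term of
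$\D$ is then controlled by \eqref{e2}, and $\na F$ by \eqref{e1}. We obtain
$$\D+\int\f{|\na F|^2}\mu\le C_0\int\Big(\f{|{\bf f}|^2}\mu+\f{g^2}\Th+|\na\J|^2\Big).$$
Because $\mu^2\le\Th$, the terms containing $B$ contribute at most
$C_0(\D^{1/2}\|B\|_4^2+\|B\|_4^4)$, and $\|B\|_4\le C_0\|d\|_4$. Because
$\lambda\ge\Lambda\Th^\beta$ and $\beta\le\f12$,
$$\|d\|_4^4+\int\f{\lambda^2d^4}\Th\le\f{2\W}{\Lambda}.$$
Consequently
\begin{equation}\label{step1}
\D+\int\f{|\na F|^2}\mu\le\f{C_0}\Lambda\W+C_0R_1,
\end{equation}
where
$$R_1=\int\Big(\f{\rho^2|\dot\u|^2+|\J\times\H|^2}\mu
+\f{(\sigma\dot\Th+qd)^2}\Th+|\na\J|^2\Big).$$

\emph{Step 2: the compressible part.}
Test \eqref{s3} with $F^2\Th^{-3\beta}$. Since $3\beta\ge1+\alpha$,
$$\int\na\Th\cdot\na(F^2\Th^{-3\beta})
=\int\Th^{1-3\beta}\big(2F\na F\cdot\na s-3\beta F^2|\na s|^2\big)
\le\int\f{|\na F|^2}\mu .$$
We have $\Q\ge\lambda d^2$ and $\lambda|d|\le|F|+|p|$, so
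$\lambda^3d^4\le2\Q F^2+2\lambda d^2p^2$. Hence
\begin{equation}\label{step2}
\W\le2\int\f{|\na F|^2}\mu+2R_2,\qquad
R_2=\int\big(|\sigma\dot\Th+qd|F^2+\lambda d^2p^2\big)\Th^{-3\beta}.
\end{equation}
Fix $\Lambda_0=4C_0$, with $C_0\ge1$ from \eqref{step1}. Then \eqref{step1}
and \eqref{step2} give
\begin{equation}\label{step3}
\D+\W+\int\f{|\na F|^2}\mu\le C(R_1+R_2).
\end{equation}

\emph{Step 3: the remainders.}
By $\sigma\le C\phi$ and \eqref{pq},
$$|\sigma\dot\Th+qd|\lesssim\phi\Th(|y|+|h|),\qquad|F|\lesssim\psi|h|+\Th .$$
The factor $\phi$ in the first bound is the essential point, because $\W$
controls only $\phi h^4$. It gives
$$R_2+\int\f{(\sigma\dot\Th+qd)^2}\Th
\lesssim\int\phi\Big(\psi(|y|+|h|)(h^2+\Th)+\Th y^2+\Th h^2\Big).$$
We have $\int\phi\Th y^2\le Y$ and $\int\phi\Th^2\le Cm$. By H\"older's
inequality the right-hand side is $O\big(Y+m+\W^{3/4}(Y+m)^{1/4}\big)$.

Korn's inequality in $L^4$ gives $\|L\|_4^4\lesssim\D+\W$. By \eqref{s4},
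\eqref{H4} and $\|\na\J\|_2=\|\Delta\H\|_2$,
$$\int\f{|\J\times\H|^2}\mu+\|\na\J\|_2^2
\lesssim Y+(\D+\W)^{1/2}\|\H\|_4^2\lesssim Y+(\D+\W)^{1/2}Y^{3/8}.$$
Finally $\|\na^2\psi\|_2^2\le C\D$, so Agmon's inequality and \eqref{G} give
$$m\le C\|\psi\|_{H^1}\|\psi\|_{H^2}\lesssim Y^{1/4}(\D+Y)^{1/2}.$$
Inserting these bounds in \eqref{step3} yields $\D+\W\lesssim Y$. All the
assertions follow, since $|\na^2{\bf v}|\le C_0|\na E|$.
\end{proof}

We record some consequences. By \eqref{en}, \eqref{poin} and
$W^{1,4}\subset L^\infty$,
\begin{equation}\label{uinf}
\|\u\|_\infty+\|\u\|_{H^1}\lesssim Y^{1/4}.
\end{equation}
We have $\int(|S|^2+\phi G^2)\lesssim m^{1/2}\G+m$, $\|S\|_4\le Cm^{1/2}\|L\|_4$
and $\|\H\|_8\le C\|\H\|_2^{7/16}\|\H\|_{H^2}^{9/16}$. With \eqref{H4} this gives
\begin{equation}\label{SM}
\|S\|_2+\|\M\|_2+\|\sqrt\phi\,G\|_2\lesssim Y^{7/16},\qquad
\|S\|_4+\|\M\|_4\lesssim Y^{5/8}.
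\end{equation}
Define
$$P=G+\Delta^{-1}\Dv\Dv(S+\M),\qquad\text{so that}\quad\Delta P=\Dv(\rho\dot\u).$$
By \eqref{SM} and \eqref{poin},
\begin{equation}\label{P}
\|\na P\|_2\lesssim Y^{1/2},\qquad\|\sqrt\phi\,P\|_2\lesssim Y^{7/16},\qquad
\|\Sigma\|_4\lesssim Y^{5/8}.
\end{equation}
Since $\na\dot\u=\dot L+L^2$, Korn's inequality and \eqref{poin} give
\begin{equation}\label{korn}
\|\dot\u\|_{H^1}+\|\dot L\|_2\lesssim(\Z+Y)^{1/2}.
\end{equation}

\subsection{An estimate for the isotropic stress}

For a vector field $\w$ put
$$\N(\w)=\tr(L\na\w)-d\Dv\w=\Dv\big((L-d\I)\w\big).$$
The direct bound for $\int P\N(\w)$ is $Y^{3/4}\|\w\|_{H^1}$, which is exactly
critical for our purposes. It can be improved because $P$ is smaller where
$\phi$ is not small, while $\w$ is smaller where $\rho$ is not small.

\begin{Lemma}\label{two}
Let $\ve=1/112$. Then
\begin{equation}\label{twoest}
\Big|\int P\,\N(\w)\Big|\lesssim Y^{3/4-\ve}\|\w\|_{H^1}
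+Y^{3/4}\|\rho\w\|_2^{1/4}\|\w\|_{H^1}^{3/4}.
\end{equation}
Moreover, with $\xi=\na\Delta^{-1}\N(\u)$, we have $\|\na\xi\|_2\lesssim Y^{1/2}$ and
\begin{equation}\label{cubic}
\Big|\int\rho\dot\u\cdot\xi\Big|+\Big|\int\Sigma:L^2\Big|+\Big|\int\M:L^2\Big|
\lesssim Y^{1-\ve}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\ell=Y^{1/2-\ve}$, $U=\{|P|>\ell\}$, and let $P^\flat$ be $P$ truncated at
the levels $\pm\ell$. Integrating by parts in the term containing $P-P^\flat$,
$$\Big|\int P\,\N(\w)\Big|\le C\|L\|_4\big(\ell\|\na\w\|_2
+\|\na P\|_2\|\w\|_{L^4(U)}\big).$$
By \eqref{P}, $\int_U\phi\le\ell^{-2}\int\phi P^2\lesssim Y^{2\ve-1/8}=Y^{-12\ve}$.
Since $1\le C(\rho+\phi)$,
$$\|\w\|_{L^4(U)}\le C\|\rho\w\|_4+C\|\phi\|_{L^{12}(U)}\|\w\|_6
\lesssim\|\rho\w\|_2^{1/4}\|\w\|_6^{3/4}+Y^{-\ve}\|\w\|_6 .$$
This proves \eqref{twoest}.

The bound on $\na\xi$ follows from $|\N(\u)|\le C|L|^2$. We have
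$\int\rho\dot\u\cdot\xi=-\int P\N(\u)$, which is $O(Y^{1-\ve})$ by
\eqref{twoest}, \eqref{uinf} and \eqref{en}. Since $\tr L^2=\N(\u)+d^2$,
$$\int\Sigma:L^2=\int S:L^2+\int Gd^2+\int P\N(\u)-\int(S+\M):\na\xi .$$
By \eqref{SM}, \eqref{ellest} and $d^2\le\phi h^2$, the first, second and fourth
terms on the right are $O(Y^{15/16})$. So is $\int\M:L^2$.
\end{proof}

\section{Estimates on the Material Derivatives}

The aim of this section is the following bound.

\begin{Proposition}\label{main}
If $\delta_0$ is small enough, then $Y_*+m_*\le C\bar\rho^{\,N(1+\gamma)}$.
\end{Proposition}

\subsection{The differential inequality}

Put
$$\B^2=\int\big(|\H|^2|\dot\H|^2+|\H|^4|L|^2\big),\qquad
\C=\f12\int\Sigma:L^2+\f32\int\rho\dot\u\cdot\xi .$$

\begin{Lemma}\label{diff}
We have
\begin{equation}\label{diffest}
\f d{dt}\left(\int\Big(\f12\rho|\dot\u|^2+\f18\sigma\Th y^2+2|\dot\H|^2\Big)-\C\right)
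+c\Z\le O\big(Y^{3/2-2\ve}+\B^2\big).
\end{equation}
\end{Lemma}

\begin{proof}
We denote by $\R$ any quantity that satisfies
$|\R|\le\eta\Z+O(Y^{3/2-2\ve}+\B^2)$ for every $\eta>0$, the implicit constant
$C$ depending on $\eta$. Note that $\f{11}8<\f75<\f32-2\ve$.

Proposition \ref{ell} gives $\|\na\psi\|_4^4+\|\na\H\|_4^4\lesssim mY$. Also
$\lambda d^2h^2\lesssim\psi\phi h^4$ and
$\Th^2(d^2+y^2)/\lambda\lesssim\psi\phi(h^4+\Th^2+\Th y^2)$. Therefore
\begin{equation}\label{src}
\int\Big(\psi|L|^4+\lambda d^2h^2+\f{\Th^2(d^2+y^2)}\lambda
+|L|^2\big(|\na\psi|^2+|\na\H|^2\big)\Big)\lesssim m^{1/2}Y\lesssim Y^{11/8}.
\end{equation}
This also bounds $\int\lambda d^4$. Since $\dot\lambda=\lambda(\beta y+O(|h|))$,
\eqref{pq} and \eqref{src} give
\begin{equation}\label{dotSG}
\dot S=2\mu(\dot D+\alpha yD),\qquad\dot G=\lambda(\dot d+\beta yd)+G_1,\qquad
\int\f{G_1^2}\lambda\lesssim Y^{11/8}.
\end{equation}
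In particular $\|\dot S\|_2^2\le Cm^{1/2}\Z$ and
$\int\dot G^2/\lambda\le C\Z+O(Y^{11/8})$.

\emph{Step 1: the momentum equation.}
Apply $D_t+d$ to \eqref{s2} and use \eqref{comm}. For every smooth $\w$,
\begin{equation}\label{var}
\int\rho\ddot\u\cdot\w=-\int(\dot\Sigma+d\Sigma-\Sigma L^T):\na\w
+O(\B\|\na\w\|_2),
\end{equation}
where the last term collects the contributions of $\M$. Take $\w=\dot\u$, so
that $\na\w=\dot L+L^2$. By \eqref{korn} the last term is of the form $\R$.
Terms bounded by $\int|\Sigma||L|^3$ are $O(Y^{11/8})$ by \eqref{P}. The term
$\int d\Sigma:\dot L=\int(2\mu dD:\dot D+Gd\dot d)$ is of the form $\R$ by
\eqref{src}.

The term $\Sigma L^T:\dot L$ contains $\dot A$, which $\Z$ does not control
with the weight $\mu$. But $L\Sigma-\Sigma L=2\mu(AD-DA)$ is symmetric, so
$$\Sigma L^T:\dot L=\Sigma:\dot LL=\tfrac12\Sigma:D_t(L^2)+\mu(AD-DA):\dot D .$$
The integral of the last term is of the form $\R$. Moving $D_t$ off $L^2$, we
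arrive at
\begin{equation}\label{mom1}
\f12\f d{dt}\int\big(\rho|\dot\u|^2-\Sigma:L^2\big)
+\int\big(\dot S:\dot D+\dot G\dot d\big)=-\f32\int\dot\Sigma:L^2+\R .
\end{equation}
Now $\dot\Sigma:L^2=\dot S:L^2+\dot Gd^2+\dot G\N(\u)$. The integrals of the
first two terms are of the form $\R$ by \eqref{src} and \eqref{dotSG}. For the
third, take $\w=\xi$ in \eqref{var}. We have $\Dv\xi=\N(\u)$ and
$$\big(\|\dot S\|_2+\|\Sigma\|_4\|L\|_4+\B\big)\|\na\xi\|_2=\R,$$
so that
$$-\int\dot G\,\N(\u)=\f d{dt}\int\rho\dot\u\cdot\xi-\int\rho\dot\u\cdot\dot\xi+\R .$$
Since $\partial_t\N(\u)=2\N(\u_t)$ and $\u_t=\dot\u-L\u$,
$$\int\rho\dot\u\cdot\dot\xi=-2\int P\N(\dot\u)
-2\int\na P\cdot(L-d\I)L\u+\int\rho\dot\u\cdot(\u\cdot\na\xi).$$
The last two terms are $O(Y^{5/4})$ by \eqref{uinf}. By \eqref{twoest} and
\eqref{korn}, the first is
$$O\big(Y^{3/4-\ve}(\Z+Y)^{1/2}+Y^{7/8}(\Z+Y)^{3/8}\big)=\R .$$
With \eqref{dotSG}, the identity \eqref{mom1} becomes
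\begin{equation}\label{mom}
\f d{dt}\Big(\f12\int\rho|\dot\u|^2-\C\Big)
+\int\Big(2\mu\big(|\dot D|^2+\alpha yD:\dot D\big)
+\lambda\big(\dot d^2+\beta yd\dot d\big)\Big)=\R .
\end{equation}

\emph{Step 2: the thermal equation.}
We have
$$\f12\f d{dt}\int\sigma\Th y^2
=\int\Big(y\,(D_t+d)(\sigma\dot\Th)-\f12y^2\sigma\dot\Th-\f12\chi d\,\Th y^2\Big).$$
Substitute \eqref{s3} for $\sigma\dot\Th$ in both places. By \eqref{comm} and
$\na\dot\Th=\Th\na y+y\na\Th$, the conduction terms give
$$-\int\Th|\na y|^2+\int\na y\cdot(2D-d\I)\na\Th=-\int\Th|\na y|^2+\R .$$
By \eqref{pq}, the terms containing $q$ or $\chi$ are
$$O\Big(\int\sqrt\lambda\,\big(|\dot d|+|yd|+d^2\big)\f{\Th|y|}{\sqrt\lambda}\Big),$$
and $|\int yd\Q|\le\Z^{1/2}(\int d^2\Q)^{1/2}$. Both are of the form $\R$ by
\eqref{src}. What remains is $\int y(\dot\Q-\f12y\Q)$. In it we use
$\dot\lambda=\lambda(\beta y+O(|h|))$ and
$\dot\J=\na\times\dot\H+O(|L||\na\H|)$, and the errors are again of the form
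$\R$. Thus
\begin{equation}\label{therm}
\begin{split}
\f12\f d{dt}\int\sigma\Th y^2+\int\Th|\na y|^2
={}&\int2\mu\Big(2yD:\dot D-\big(\tfrac12-\alpha\big)y^2|D|^2\Big)\\
&+\int\lambda\Big(2yd\dot d-\big(\tfrac12-\beta\big)y^2d^2\Big)\\
&+\int\Big(2y\J\cdot\na\times\dot\H-\tfrac12y^2|\J|^2\Big)+\R .
\end{split}
\end{equation}

\emph{Step 3: the induction equation.}
Apply $D_t+d$ to \eqref{s4} and test with $\dot\H$. By \eqref{comm},
$$\Big|\f12\f d{dt}\|\dot\H\|_2^2+\|\na\dot\H\|_2^2\Big|
\le C\int\Big(|L||\na\H||\na\dot\H|+\big(|\dot L|+|L|^2\big)|\H||\dot\H|
+|L||\dot\H|^2\Big).$$
The first two terms are handled by \eqref{src} and \eqref{korn}. The third is
at most $C\|L\|_4\|\dot\H\|_{8/3}^2\lesssim Y^{7/8}(\Z+Y)^{3/8}$. Hence
\begin{equation}\label{ind}
\f12\f d{dt}\|\dot\H\|_2^2+\|\na\dot\H\|_2^2=\R .
\end{equation}

\emph{Step 4: positivity.}
Add \eqref{mom}, $\f14$ times \eqref{therm}, and $4$ times \eqref{ind}. The
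integrand of the dissipation is
$$2\mu\,\mathfrak q_\alpha(\dot D,yD)+\lambda\,\mathfrak q_\beta(\dot d,yd)
+\tfrac14\Th|\na y|^2+\tfrac18y^2|\J|^2-\tfrac12y\J\cdot\na\times\dot\H
+4|\na\dot\H|^2,$$
where, for $\f14\le a<\f12$,
$$\mathfrak q_a(X_1,X_2)=|X_1|^2-\big(\tfrac12-a\big)X_1:X_2
+\tfrac14\big(\tfrac12-a\big)|X_2|^2
\ge\tfrac12|X_1|^2+\tfrac18\big(\tfrac12-a\big)|X_2|^2 .$$
Also $\f12|y\J||\na\times\dot\H|\le\f1{16}y^2|\J|^2+2|\na\dot\H|^2$. The
dissipation is therefore at least $2c\Z$, and we choose $\eta=c$.
\end{proof}

\subsection{The time integral of $Y$}

\begin{Lemma}\label{intY}
We have $\displaystyle\int_0^TY\,dt\lesssim Y_*^{1/2}$.
\end{Lemma}

\begin{proof}
Test \eqref{s2}, \eqref{s3}, \eqref{s4} with $\dot\u$, $y$, $\dot\H$ respectively:
\begin{align*}
\int\rho|\dot\u|^2&=-\int\big(S:\dot D+G\dot d\big)-\int(\Sigma+\M):L^2-\int\M:\dot L,\\
\int\sigma\Th y^2&=\int\big(-2\psi\na\psi\cdot\na y+\Q y-qdy\big),\\
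\int|\dot\H|^2&=\int\big(-\na\H:\na\dot\H+\dot\H\cdot(L-d\I)\H\big).
\end{align*}
By \eqref{G}, $\int(G^2+q^2)/\lambda\lesssim\G$. By \eqref{H4} and \eqref{ellest},
$$\int\big(|\H||\dot\H||L|+|\H|^2|L|^2\big)\lesssim Y^{15/16}.$$
This bounds the last term of the third identity. It also shows that
$$\int\M:\dot L=\f d{dt}\int\M:L+O(Y^{15/16}).$$
Together with \eqref{cubic}, we obtain
$$\int\big(\rho|\dot\u|^2+\sigma\Th y^2+|\dot\H|^2\big)
=-\f d{dt}\int\M:L+O\big(\G^{1/2}\Z^{1/2}+Y^{1-\ve}\big).$$
Testing \eqref{s2} with $\u$ gives
$$\Big|\int\M:L\Big|\le\Big|\int\rho\dot\u\cdot\u\Big|+\Big|\int\Sigma:L\Big|
\lesssim Y^{1/2}+\G\lesssim Y^{1/2}.$$
Integrate in time, use $\int_0^T\G\,dt\lesssim1$, and absorb $Y^{1-\ve}$ by
Young's inequality.
\end{proof}

\subsection{Estimates on the magnetic field}

\begin{Lemma}\label{mag}
We have $\displaystyle\int_0^T\B^2dt\lesssim Y_*^{11/12}$.
\end{Lemma}

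\begin{proof}
Let $X=1+\|\na\H\|_2^2\le\G$ and
$$X_*=\sup_{[0,T]}X+\int_0^T\big(\|\Delta\H\|_2^2+\||L||\H|\|_2^2\big)dt .$$
Test \eqref{s4} with $-\Delta\H$, and use
$$\int|L||\na\H|^2\le C\|L\|_4X^{5/8}\|\Delta\H\|_2^{3/4},\qquad
\||L||\H|\|_2^2\le C\|L\|_4^2X^{3/4}.$$
This gives
$$X'+\|\Delta\H\|_2^2+\||L||\H|\|_2^2
\le C\big(\|L\|_4^{8/5}X+\|L\|_4^2X^{3/4}\big).$$
We have $\int_0^TX\,dt\lesssim1$, and $\int_0^T\|L\|_4^4dt\lesssim Y_*^{1/2}$ by
Lemma \ref{intY}. H\"older's inequality yields
$$X_*\lesssim1+Y_*^{1/5}X_*^{2/5}+Y_*^{1/4}X_*^{1/4},
\qquad\text{hence}\quad X_*\lesssim Y_*^{1/3}.$$

Next let $u_*=1+\sup_t\|\u\|_\infty\lesssim Y_*^{1/4}$ and
$H_*=\sup_t\|\H\|_\infty$. Apply Duhamel's formula to
$\H_t-\Delta\H=\na\times(\u\times\H)$ on $[\max\{0,t-\tau\},t]$, with
$\tau\le1$:
$$H_*\le\|\H_0\|_\infty+C\tau^{-1/4}\sup_t\|\H\|_6+C\tau^{1/2}u_*H_* .$$
The choice $\tau=cu_*^{-2}$ gives $H_*^2\le Cu_*X_*\lesssim Y_*^{7/12}$. By
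\eqref{s4}, $\int_0^T\B^2dt\le CH_*^2X_*\lesssim Y_*^{11/12}$.
\end{proof}

\subsection{Proof of Proposition \ref{main}}

Integrate \eqref{diffest} in time. We have $Y(0)\le C$, and
$|\C|\lesssim Y^{1-\ve}$ by \eqref{cubic}. Lemmas \ref{intY} and \ref{mag} give
$$Y_*\lesssim1+Y_*^{1-\ve}+Y_*^{1/2-2\ve}\,Y_*^{1/2}+Y_*^{11/12}.$$
Hence $Y_*\lesssim1$, and then $m_*\lesssim1$ by Proposition \ref{ell}. By the
definition of $\Gamma$, this means that
$$Y_*+m_*\le Cm_*^{N\delta}\,\bar\rho^{\,N(1+\gamma)}$$
with an absolute $N$. Take $\delta_0=\min\{\f1{10},\f1{2N}\}$ and absorb the
power of $m_*$.\qed

\section{Density Bounds and Global Existence}

By Proposition \ref{main}, the relation $f\lesssim g$ now implies
$f\le C\bar\rho^{\,N(1+\gamma)}g$. Put $z=(1+\Z)^{1/2}$, so that
$\int_0^Tz^2dt\lesssim1$.

\subsection{Bounds on the density}

\begin{Lemma}\label{dens}
If $N_0$ is large enough, then $(\rho,\theta)$ stays in a compact subset of
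$I\times(0,\infty)$ that does not depend on $T\le T_0$.
\end{Lemma}

\begin{proof}
Let $\omega=\na\times\u$. By \eqref{ellest} and \eqref{poin},
$\|F\|_{H^1}\lesssim1$. Since $|d|\le|h|\le|F|+|p|$, it follows that
$$\|L\|_6+\|\na\mu\|_6+\|\J\times\H\|_6\lesssim1 .$$
The momentum equation can be written as
$$\na F-\na\times(\mu\omega)=\rho\dot\u-\J\times\H-2(L^T-d\I)\na\mu,$$
and $\Dv(\mu\omega)=\omega\cdot\na\mu$. The Helmholtz decomposition and
\eqref{korn} give, for $r=3$ and $r=4$,
$$\|F\|_{W^{1,r}}+\|\mu\omega\|_{W^{1,r}}\lesssim z+\||L||\na\mu|\|_r .$$
For $r=3$ the last term is $O(1)$. Hence
$\|L\|_{12}\le C(\|d\|_{12}+\|\omega\|_{12})\lesssim z$. For $r=4$ the last
term is at most $\|L\|_{12}\|\na\mu\|_6$. Thus
\begin{equation}\label{flux}
\|F\|_{W^{1,4}}+\|\mu\omega\|_{W^{1,4}}+\|h\|_\infty+\|\omega\|_\infty
+\|L\|_{12}\lesssim z .
\end{equation}

Define $\Xi(\rho)=\int_{1/2}^\rho\f{dr}{r\phi(r)}$. By \eqref{s1},
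$D_t\Xi(\rho)=-h/\Lambda$. Integrating along particle paths,
\begin{equation}\label{Xi}
|\Xi(\rho)|\le C\bar\rho^{\,N(1+\gamma)},
\end{equation}
with $N$ absolute. In case (A), $\bar\rho\le2$. In case (B),
$\Xi(\rho)\ge c\rho^b$ for $\rho\ge1$, so
$\bar\rho^{\,b}\le C\bar\rho^{\,N(1+\gamma)}$. Taking $N_0=N+1$ gives
$\bar\rho\le C$. In both cases $|\Xi|$ tends to infinity at the two ends of
$I$, so \eqref{Xi} confines $\rho$ to a compact subset of $I$. The bounds on
$\theta$ follow from Lemma \ref{basic} and Proposition \ref{main}.
\end{proof}

From now on $\Gamma\le C$.

\subsection{Higher regularity}

Let $V=(\u,\Th,\H)$ and $W=(\rho,V)$.

\begin{Lemma}\label{lip}
We have
\begin{equation}\label{crit}
\sup_{[0,T]}\|W\|_{W^{1,4}}+\int_0^T\|\na V\|_\infty^2dt\le C .
\end{equation}
\end{Lemma}

\begin{proof}
We already know that $\|V\|_{W^{1,6}}\le C$ and
$\|\dot\Th\|_4+\|\dot\H\|_4\le Cz$. Equation \eqref{s4} gives
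$\|\H\|_{W^{2,4}}\le Cz$. By \eqref{flux} and interpolation between $L^6$ and
$L^{12}$, $\|L\|_8^2+\|\J\|_8^2\le Cz$. Hence \eqref{s3} gives
$\|\Th\|_{W^{2,4}}\le Cz$.

For the density we argue as in \cite{HLX}. Let $n=e+\|\na\rho\|_4$. From
$d=(F+p)/(\lambda+2\mu)$ and \eqref{flux},
$$\|\na^2\u\|_4\le C\big(\|\na d\|_4+\|\na\omega\|_4\big)\le Czn .$$
The Beale--Kato--Majda inequality
$$\|L\|_\infty\le C\big(\|d\|_\infty+\|\omega\|_\infty\big)
\log\big(e+\|\na^2\u\|_4\big)+C\|L\|_2+C$$
gives $\|L\|_\infty\le Cz\log(e+z)\log n$. Differentiating \eqref{s1} in space,
$$n'\le C\big(\|L\|_\infty n+\|\na d\|_4\big)\le Cz\log(e+z)\,n\log n .$$
Since $z\log(e+z)$ is bounded in $L^1(0,T)$, we get $n\le C$. Then
$\|V\|_{W^{2,4}}\le Cz$, which proves \eqref{crit}.
\end{proof}

\begin{Lemma}\label{high}
Suppose that \eqref{crit} holds and that $(\rho,\theta)$ stays in a compact
subset of $I\times(0,\infty)$. Then $\sup_{[0,T]}\|W\|_{H^k}\le C_k$ for every
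integer $k\ge4$.
\end{Lemma}

\begin{proof}
Divide \eqref{s2} by $\rho$ and \eqref{s3} by $\sigma$. Then
$$V_t=\Dv\big({\mathcal A}(W)\na V\big)+{\mathcal F},$$
where ${\mathcal F}$ is a sum of terms $a(W)\na W$ and $a(W)\na W\,\na V$ with
smooth $a$. By Korn's inequality,
$\int{\mathcal A}\na f:\na f\ge c\|\na f\|_2^2$. We use Moser's estimate
$\|a(W)\|_{H^k}\le C(1+\|W\|_{H^k})$, the corresponding product estimate, and
the commutator estimate
$$\|\partial^k(fg)-f\partial^kg\|_2\le C\big(\|\na f\|_{r_1}\|g\|_{W^{k-1,r_2}}
+\|\na f\|_{W^{k-1,r_3}}\|g\|_{r_4}\big).$$
Here $\partial^k$ is a derivative of order at most $k$, and
$\f1{r_1}+\f1{r_2}=\f1{r_3}+\f1{r_4}=\f12$. Always placing the factor $\na\rho$
of lowest order in $L^4$, we find
\begin{align*}
&\|[\partial^k,{\mathcal A}]\na V\|_2+\|{\mathcal F}\|_{H^{k-1}}
+\|[\partial^k,\u]\cdot\na\rho\|_2+\|[\partial^k,\rho]d\|_2\\
&\qquad\le C\big(1+\|\na V\|_\infty\big)\big(1+\|W\|_{H^k}\big)+C\|V\|_{W^{k,4}} .
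\end{align*}
Moreover $\|V\|_{W^{k,4}}\le\eta\|V\|_{H^{k+1}}+C_\eta\|V\|_{H^k}$, and the
remaining term $\int\rho\,\partial^kd\,\partial^k\rho$ is at most
$C\|\na V\|_{H^k}\|\rho\|_{H^k}$. The $H^k$ energy estimate is therefore
$$\f d{dt}\|W\|_{H^k}^2+c\|\na V\|_{H^k}^2
\le C\big(1+\|\na V\|_\infty^2\big)\big(1+\|W\|_{H^k}^2\big).$$
Gronwall's lemma completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{mt}}

With the Lorentz force written as $\J\times\H$, the system \eqref{sys} consists
of a transport equation for $\rho$ coupled to a symmetric, strongly parabolic
system for $V$. The local theory for such systems \cite{VH,Kaw}, whose proof
applies equally on the torus, gives the following. For $k\ge4$ and $H^k$ data
with $(\rho_0,\theta_0)$ in a compact subset of $I\times(0,\infty)$, there is a
unique solution that is continuous with values in $H^k$. Its existence time is
bounded below in terms of the $H^k$ norm of the data and the compact set. The
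constraint $\Dv\H=0$ is preserved, because
$$\partial_t\Dv\H+\Dv(\u\Dv\H)=\Delta\Dv\H .$$
By Lemma \ref{high}, the $H^4$ solution with smooth data is smooth as long as
it exists. It solves \eqref{mhd}, which is equivalent to \eqref{sys} for
smooth solutions.

Let $[0,T^*)$ be its maximal interval of existence, and suppose that
$T^*<\infty$. Apply Lemmas \ref{dens}--\ref{high} with $T_0=T^*$. The $H^4$
norm stays bounded on $[0,T^*)$, and $(\rho,\theta)$ stays in a compact subset
of $I\times(0,\infty)$. The solution can then be continued beyond $T^*$, which
is a contradiction. This completes the proof of Theorem \ref{mt}.\qed

\end{document}
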